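\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\haus}{\mathcal H^{N-1}}
\newcommand{\Om}{\widetilde\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\per}{\operatorname{Per}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1 (#2).}}

\title[Small-strain limit of failure models without interpenetration]{The small-strain limit of variational models for material failure without interpenetration of matter}
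\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the small-strain $\Gamma$-limit of variational models for cavitation and brittle fracture in finite elasticity, where deformations preserve orientation and are one-to-one almost everywhere. The result holds in every dimension, with no second-gradient terms and no assumptions on the cracks. The limit is neither the linear Griffith energy nor its variant with the Signorini contact condition. A crack that opens or slides is charged with its area. A crack whose faces overlap is also admissible, because a thin layer of material can be expelled. It is charged with up to twice its area, according to an explicit function of the angle between the jump and the crack. We deduce the convergence of minimizers and show that the contact condition characterizes the displacements on which the limit agrees with Griffith's energy.
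\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and overview}
In finite elasticity, models of material failure are posed on deformations that preserve orientation and are injective almost everywhere. For the Eulerian-Lagrangian models of Bresciani, Friedrich, and Mora-Corral \cite{BFM}, injectivity is what gives a meaning to fields on the deformed body. Failure is governed there by the energy of Henao and Mora-Corral \cite{HMC}, which we write as
\begin{equation}\label{eq:Eeps}
\mathcal E_\eps(y):=\frac1{\eps^2}\int_{\Om}W(\nabla y)\,dx+\haus(J_y)+\lambda\,\mathcal S(y).
\end{equation}
The second term is the area of the cracks in the reference configuration. The third one is the area of the surface that cracks and cavities create in the deformed configuration. The case $\lambda=0$ is the model of \cite{GP,DML}. The parameter $\eps$ is the size of the strain at which the body breaks, and it is small for brittle materials.

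The works just quoted provide minimizers. We ask which geometrically linear theory these models reduce to as $\eps\to0$. There are two classical candidates for the energy of the displacement $u=(y-\id)/\eps$. One is the linear Griffith energy, which ignores interpenetration. The other is the same energy subject to the contact condition $[u]\cdot\nu_u\ge0$ on the jump set, see \cite{CCF}.

We show that neither is the $\Gamma$-limit, and we compute the limit. Given a jump $\zeta\neq0$ and a unit normal $\nu$, define the closing angle $\alpha\in[-\frac\pi2,\frac\pi2]$ by $\sin\alpha=-\zeta\cdot\nu/|\zeta|$. Up to the factor $1+2\lambda$, the limiting surface density is
\begin{equation}\label{eq:phi}
\varphi(\zeta,\nu):=\begin{cases}1&\text{if }\alpha\le0,\\ \cos\alpha+\sqrt3\sin\alpha&\text{if }0\le\alpha\le\pi/3,\\ 2&\text{if }\alpha\ge\pi/3.\end{cases}
\end{equation}
The value $2$ is the price of cutting out a layer of thickness of order $\eps$ and moving it away. For $0<\alpha<\pi/3$ there is a cheaper option: a fine staircase in which sliding facets alternate with crushed facets at the angle $\pi/3$. The main point is that no other mechanism does better, whether it involves rotating fragments, buckling, extrusion, or cavities.

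The lower bound rests on three observations. First, near a jump point the material that follows either face of the crack can be separated from the rest by cuts of vanishing area. Second, injectivity forces almost every line parallel to the jump to cross material that follows neither face. Together with a calibration in the orthogonal direction, this gives \eqref{eq:phi}. Third, at scales between $\eps^2$ and $\eps$ the body is piecewise rigid, so that $\mathcal S$ counts each effective crack twice.

\subsection{Literature on linearization in fracture}
Without cracks, linear elasticity was derived by $\Gamma$-convergence in \cite{DNP} from the rigidity estimate of \cite{FJM}. With cracks, and without injectivity, Friedrich obtained the linear Griffith energy in the plane \cite{F17} from the estimate in \cite{FS}. In higher dimensions he obtained it after adding a second-gradient term \cite{F20}. Such terms are also used in the recent work \cite{FMZ}.

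The closest work is by Almi, Davoli, and Friedrich \cite{ADF}, who treat injective deformations in the plane, for the second-gradient model and $\lambda=0$. They prove that the contact condition holds in the limit if the energies converge to the Griffith energy, and that every displacement satisfying it can be approximated in this way. They also show by a counterexample that the condition may fail otherwise. The $\Gamma$-limit was not determined. The idea of trading overlap for additional crack surface comes from their paper. Displacements with the value $\infty$, and the factor $2$ for collapsed voids, appear in the theory of material voids \cite{BCS,CF}.

As a tool we need a quantitative form of the piecewise rigidity theorem of \cite{CGP}. Planar estimates of this kind are in \cite{FS,F18}, and linear estimates for small cracks in \cite{CCS}. For lack of a published reference in the form we need, we prove it in the Appendix.

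\subsection{Main results}
Let $N\ge2$ and let $\Omega\subset\Om\subset\R^N$ be bounded Lipschitz domains. Set $U:=\Om\setminus\overline\Omega$ and $\Gamma:=\partial\Omega\cap\Om$. We assume that $\haus(\overline\Gamma\cap\partial\Om)=0$, that is, the edge of the Dirichlet boundary $\Gamma$ is negligible. Given $g\in W^{1,\infty}(\R^N;\R^N)$, the admissible class is
\[
\mathcal Y_\eps:=\{y\in GSBV^2(\Om;\R^N):\ \det\nabla y>0\text{ a.e.},\ y\text{ a.e.\ injective},\ y=\id+\eps g\text{ on }U\}.
\]
Let $\lambda\ge0$ and write $d(F):=\operatorname{dist}(F,SO(N))$. The density $W\colon\R^{N\times N}\to[0,+\infty]$ is a Borel function with the following properties.
\begin{enumerate}[(W1)]
\item \textbf{Invariance and regularity:} $W(RF)=W(F)$ for $R\in SO(N)$, $W(I)=0$, and $W$ is $C^2$ near $I$.
\item \textbf{Coercivity:} $W\ge c\,d^2$ for some $c>0$.
\item \textbf{Control of the minors:} if $\lambda>0$, then $|\cof F|+|\det F|\le C(1+W(F))$.
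\end{enumerate}
The quadratic form $\mathcal Q:=D^2W(I)$ depends only on the symmetric part of its argument.

Fragments may move by much more than $\eps$, so we regard displacements as maps into the compactification $\R^N\cup\{\infty\}$. Their convergence in measure refers to the chordal metric. Let $\mathcal A$ be the set of measurable $u\colon\Om\to\R^N\cup\{\infty\}$ such that $u=g$ on $U$, the set $D_u:=\{u=\infty\}$ has finite perimeter, and $u\chi_{\Om\setminus D_u}\in GSBD^2(\Om)$. For $u\in\mathcal A$ we define
\begin{equation}\label{eq:E}
\mathcal E(u):=\frac12\int_{\Om\setminus D_u}\mathcal Q(e(u))\,dx+(1+2\lambda)\Big(\haus(\partial^*D_u\cap\Om)+\int_{J_u\cap D_u^{(0)}}\varphi([u],\nu_u)\,d\haus\Big).
\end{equation}

\begin{theorem}[Small-strain limit]\label{thm:main}
Let $\eps_k\to0^+$. For $y_k\in\mathcal Y_{\eps_k}$ write $u_k:=(y_k-\id)/\eps_k$. Then:
\begin{enumerate}[(i)]
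\item If $\sup_k\mathcal E_{\eps_k}(y_k)<\infty$, a subsequence of $(u_k)_k$ converges in measure to some $u\in\mathcal A$.
\item If $u_k\to u\in\mathcal A$ in measure, then $\mathcal E(u)\le\liminf_k\mathcal E_{\eps_k}(y_k)$.
\item For every $u\in\mathcal A$ there are $y_k\in\mathcal Y_{\eps_k}$ with $u_k\to u$ in measure and $\mathcal E_{\eps_k}(y_k)\to\mathcal E(u)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item No modification of the sequence is needed in (i).
\item The maps in (iii) have bounded gradients, and their $L^\infty$-norms are bounded in terms of $\Om$. Hence the theorem also holds within the confined class $\mathcal Y^{\rm frac}_{p,b}$ of \cite{BFM} for large $b$. Energy densities that blow up as $\det F\to0^+$ are allowed.
\item We treat only the failure energy \eqref{eq:Eeps}. The Eulerian fields of \cite{BFM}, and the perimeter term added there to control them, are not included. Nor do we treat notions of non-interpenetration stronger than almost everywhere injectivity.
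\end{enumerate}
\end{remark}

\subsection{Structure of the paper}
Section~\ref{sec:prel} collects the tools. Section~\ref{sec:conv} contains the compactness result and the analysis at jump points, which is the core of the paper. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gamma}. Section~\ref{sec:appl} discusses minimizers, the contact condition, and a compression test. The Appendix contains the proof of the rigidity estimate.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
We write $|A|$ for the Lebesgue measure of $A$, $\partial^*A$ for its essential boundary, $\per(A)$ for its perimeter in $\R^N$, and $A^{(s)}$ for its points of density $s$. Inclusions between surfaces hold up to $\haus$-null sets. The unit ball of $\R^m$ has measure $\omega_m$. The space $GSBV^q$ consists of the $GSBV$-maps with $\nabla u\in L^q$ and $\haus(J_u)<\infty$. The spaces $SBV^q$ and $GSBD^2$ are defined likewise, the latter with the symmetric gradient $e(u)$ in place of $\nabla u$. The jump is $[u]=u^+-u^-$, with $\nu_u$ pointing towards the side of $u^+$. In this section, $O$ is a bounded Lipschitz domain.

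\subsection{Maps of bounded variation and bounded deformation}
From \cite{AFP} we use Ambrosio's compactness theorem (Theorems 4.7 and 4.8) and the local structure and compactness of Caccioppoli partitions (Theorems 4.17 and 4.19). We also use the coarea formula for scalar $w\in GSBV^2(O)$:
\begin{equation}\label{eq:coarea}
\int_\R\haus\big(O\cap\partial^*\{w>s\}\setminus J_w\big)\,ds=\int_O|\nabla w|\,dx .
\end{equation}
By \cite[Theorem 11.3]{DM}, a finite limit in measure of maps in $GSBD^2(O)$ with bounded $\|e(\cdot)\|_{L^2}$ and bounded jump area lies in $GSBD^2(O)$.

\begin{theorem}[{Density in $GSBD^2$, \cite[Theorem 1.1]{CC}}]\label{thm:CC}
For $w\in GSBD^2(O)$ there are $w_k\in SBV^2(O;\R^N)$ with $w_k,\nabla w_k\in L^\infty$ such that $w_k\to w$ in measure, $e(w_k)\to e(w)$ in $L^2$, and $\haus(J_{w_k}\triangle J_w)\to0$.
\end{theorem}

\begin{theorem}[{Polyhedral approximation, \cite[Theorem 3.1]{CT}}]\label{thm:CT}
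For $z\in SBV^2(O;\R^m)\cap L^\infty$ there are uniformly bounded $z_i\in SBV^2(O;\R^m)$ such that $z_i\to z$ and $\nabla z_i\to\nabla z$ in $L^2$, with the following properties. The set $J_{z_i}$ agrees, up to a null set, with the intersection $\Sigma_i$ of $O$ with finitely many closed $(N-1)$-simplices, and $z_i\in W^{1,\infty}(O\setminus\Sigma_i)$. Moreover,
\[
\limsup_i\int_{\Sigma_i\cap\overline A}h(z_i^+,z_i^-,\nu_{z_i})\,d\haus\le\int_{J_z\cap\overline A}h(z^+,z^-,\nu_z)\,d\haus
\]
for every open $A\subset\subset O$ and every finite upper semicontinuous $h\ge0$ with $h(a,b,\nu)=h(b,a,-\nu)$.
\end{theorem}

The next lemma is the piecewise Poincar\'e inequality, cf.\ \cite{F18}.

\begin{lemma}[Cutting along level sets]\label{lem:cut}
Let $v\in GSBV^2(O;\R^N)$ and $T>0$. There is a map $c$ with $\|v-c\|_{L^\infty}\le\sqrt N\,T$ that is constant on the sets of a Caccioppoli partition whose interfaces outside $J_v$ have area at most $N\|\nabla v\|_{L^1}/T$.
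\end{lemma}
\begin{proof}
Cut each component of $v$ at the levels $s+T\mathbb Z$, with $s\in(0,T)$ chosen by \eqref{eq:coarea}.
\end{proof}

\subsection{Rigidity}
For a cube $Q$ and $1<r<\infty$, the estimate of \cite{FJM} (see \cite[Section 2.4]{CS} for $r\ne2$) reads
\begin{equation}\label{eq:FJM}
\min_{R\in SO(N)}\|\nabla y-R\|_{L^r(Q)}\le C\|d(\nabla y)\|_{L^r(Q)}\qquad\text{for all }y\in W^{1,r}(Q;\R^N).
\end{equation}

\begin{theorem}[{Qualitative piecewise rigidity, \cite[Theorems 1.1 and A.1]{CGP}}]\label{thm:CGP}
Let $u\in SBV(O;\R^N)$ with $\haus(J_u)<\infty$. If $\nabla u\in SO(N)$ a.e., or if $e(u)=0$ a.e., then $u$ is affine on the sets of a Caccioppoli partition.
\end{theorem}

The following quantitative version is proved in the Appendix.

\begin{theorem}[Quantitative piecewise rigidity]\label{thm:rig}
Let $y\in GSBV^2(O;\R^N)$ and $\delta>0$ with $\|d(\nabla y)\|_{L^2}\le\delta$. There are a Caccioppoli partition $(P_j)_j$ of $O$, rotations $R_j$, and vectors $b_j$ such that $v:=y-\sum_j(R_jx+b_j)\chi_{P_j}$ satisfies
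\[
\sum\nolimits_j\per(P_j)\le C\big(1+\haus(J_y)\big),\qquad\|v\|_{L^\infty}+\|\nabla v\|_{L^2}\le C\delta,\qquad C=C(O).
\]
\end{theorem}

Two different rigid motions agree on a set of codimension at least two. We use this through a Hardy inequality.

\begin{lemma}[Hinges]\label{lem:hardy}
Let $p(x)=Ax+b$, where $A\neq0$ is skew-symmetric or a multiple of the difference of two rotations. Then $\int_P|A|/|p|\,dx\le\sqrt N\per(P)$ for every bounded set $P$ of finite perimeter.
\end{lemma}
\begin{proof}
After scaling and multiplying by a rotation, $A$ is skew-symmetric or of the form $R-I$. By the real normal form, there is an invariant plane, with invariant orthogonal complement, on which $A$ is conformal with ratio at least $|A|/\sqrt N$. If $\pi$ is the projection onto this plane, then $|p(x)|\ge|A|\,|\pi x-z|/\sqrt N$ for some $z$ in the plane. The unit field $(\pi x-z)/|\pi x-z|$ has divergence $1/|\pi x-z|$. Apply the Gauss--Green formula to a regularization of it.
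\end{proof}

\subsection{The surface energy}
Let $y\in GSBV^2(O;\R^N)$ have integrable $\cof\nabla y$ and $\det\nabla y$. Following \cite{HMC}, for $\eta\in C^\infty_c(O\times\R^N;\R^N)$ with variables $(x,\xi)$ we set
\[
\mathcal S_y(\eta):=\int_O\cof\nabla y\cdot D_x\eta(x,y(x))+\det\nabla y\,\operatorname{div}_\xi\eta(x,y(x))\,dx,\qquad\mathcal S(y):=\sup_{|\eta|\le1}\mathcal S_y(\eta).
\]
If $\mathcal S(y)<\infty$, then $\mathcal S_y$ is a vector measure, and we put $\sigma_y(A):=|\mathcal S_y|(A\times\R^N)$. Under a simultaneous dilation of $x$ and $y$, the measure $\sigma_y$ scales like $\haus$.

Let $\mathcal S_{z,A}$ denote the same integral for a map $z$, restricted to a set $A$ of finite perimeter. For smooth $z$ the integrand is the divergence of $(\cof\nabla z)^\top\eta(x,z(x))$, so that
\begin{equation}\label{eq:GG}
\mathcal S_{z,A}(\eta)=\int_{O\cap\partial^*A}\eta(x,z(x))\cdot(\cof\nabla z)\nu_A\,d\haus .
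\end{equation}
By mollification, every $L$-Lipschitz map $z\colon\R^N\to\R^N$ satisfies
\begin{equation}\label{eq:GG2}
|\mathcal S_{z,A}(\eta)|\le L^{N-1}\int_{O\cap\partial^*A}\sup\nolimits_\xi|\eta(x,\xi)|\,d\haus .
\end{equation}

\section{Convergence results}\label{sec:conv}

\subsection{Compactness}
This subsection does not use injectivity.

\begin{proposition}[Compactness of displacements]\label{prop:comp}
Let $\eps_k\to0^+$ and let $y_k=\id+\eps_ku_k\in GSBV^2(\Om;\R^N)$ be such that $\|d(\nabla y_k)\|_{L^2}/\eps_k$ and $\haus(J_{y_k})$ are bounded. Along a subsequence, $u_k\to u$ in measure, and there are $v\in SBV^2\cap L^\infty$ and a Caccioppoli partition $(P_j)_j$ such that on each $P_j$ either $u=\infty$, or $u=v+p_j$ with $p_j$ affine and $e(p_j)=0$. Moreover, $u\chi_{\Om\setminus D_u}\in GSBD^2(\Om)$ and
\begin{equation}\label{eq:bulk}
\frac12\int_{\Om\setminus D_u}\mathcal Q(e(u))\,dx\le\liminf_k\frac1{\eps_k^2}\int_{\Om}W(\nabla y_k)\,dx .
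\end{equation}
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:rig}, $u_k=v_k+p_j^k$ on $P^k_j$, where $p^k_j=(R^k_jx+b^k_j-x)/\eps_k$. The perimeters of the partitions are bounded, and so are $\|v_k\|_{L^\infty}$, $\|\nabla v_k\|_{L^2}$, and $\haus(J_{v_k})$. Order the pieces by volume. Along a subsequence, $P^k_j\to P_j$ for a Caccioppoli partition $(P_j)_j$, $v_k\to v$ a.e., and $\nabla v_k\rightharpoonup\nabla v$ in $L^2$.

For each $j$ we may assume that the coefficients of $p^k_j$ converge or diverge. In the first case the limit $p_j$ has a skew-symmetric gradient. In the second case $|p^k_j|\to\infty$ in measure, since a nonzero affine map vanishes on a null set. This gives $u$ and its structure. Let $E$ be a finite union of pieces of the first kind. The maps $u\chi_E$ have uniformly bounded jump area and symmetric gradient $\chi_Ee(v)$. Letting $E$ increase, we get $u\chi_{\Om\setminus D_u}\in GSBD^2(\Om)$.

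Let $E_k$ be the corresponding union of the sets $P^k_j$, and let $\chi_k$ be the characteristic function of $E_k\cap\{|\nabla u_k|\le\eps_k^{-1/2}\}$. Then $\chi_k\nabla u_k\rightharpoonup\chi_E\nabla u$ in $L^2$. By Taylor's formula,
\[
\eps_k^{-2}W(\nabla y_k)\ge\tfrac12\mathcal Q(\chi_k\nabla u_k)-o(1)|\chi_k\nabla u_k|^2 .
\]
Since $\mathcal Q$ is convex, \eqref{eq:bulk} follows by letting first $k\to\infty$ and then $E$ increase.
\end{proof}

\begin{corollary}[Structure of $GSBD^2$]\label{cor:struct}
Every $w\in GSBD^2(\Om)$ has the form $v+\sum_jp_j\chi_{P_j}$, with $v$, $p_j$, and $P_j$ as above.
\end{corollary}
\begin{proof}
Take $w_k$ from Theorem~\ref{thm:CC} and $\eps_k\to0$ with $\eps_k\|\nabla w_k\|^2_{L^\infty}\le1$. Then $d(I+\eps_k\nabla w_k)\le\eps_k(|e(w_k)|+C)$, and Proposition~\ref{prop:comp} applies.
\end{proof}

\subsection{Blow-up sequences}
Fix a unit vector $\nu$ and two distinct values $u^-\in\R^N$ and $u^+\in\R^N\cup\{\infty\}$. Set $\zeta:=u^+-u^-$ and $\varphi(\infty,\nu):=1$. Let $B:=B_3(0)$ and $B^\pm:=B\cap\{\pm x\cdot\nu>0\}$.

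\begin{definition}[Blow-up sequence]\label{def:blow}
A sequence $y_k=\id+t_ku_k\in GSBV^2(B;\R^N)$ with $t_k\to0^+$ is a blow-up sequence if each $y_k$ is a.e.\ injective with positive Jacobian and
\[
u_k\to u^\pm\text{ in measure on }B^\pm,\qquad\sup\nolimits_k\haus(J_{y_k})<\infty,\qquad\int_BW(\nabla y_k)\,dx=o(t_k^2).
\]
\end{definition}

We call the jump \emph{closing} if $\zeta$ is finite and $\zeta\cdot\nu<0$. In that case we put $n:=-\zeta/|\zeta|$, write $\nu=\cos\alpha\,\tau+\sin\alpha\,n$ with a unit vector $\tau\perp n$, and define the oblique cylinder
\[
Z:=\{x'+sn:\ x'\in\nu^\perp,\ |x'|<1,\ |s|<1\}.
\]
Otherwise $Z:=B_1(0)$. For closing jumps,
\begin{equation}\label{eq:dual}
\varphi(\zeta,\nu)=\max_{0\le c\le1/2}2\big(c\cos\alpha+\sqrt{1-c^2}\,\sin\alpha\big).
\end{equation}

\begin{proposition}[Cost of a jump]\label{prop:jump}
Let $(y_k)_k$ be a blow-up sequence. Then:
\begin{enumerate}[(i)]
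\item $\liminf_k\haus(J_{y_k}\cap Z)\ge\omega_{N-1}\varphi(\zeta,\nu)$.
\item If $\lambda>0$ and $\sup_k\sigma_{y_k}(B)<\infty$, then $\liminf_k\sigma_{y_k}(Z')\ge2\omega_{N-1}\varphi(\zeta,\nu)$ for every open set $Z'$ with $\overline Z\subset Z'\subset B$.
\end{enumerate}
\end{proposition}

The proof takes four lemmas. Choose $\delta_k\to0$ so slowly that $\delta_k\ge t_k^{1/4}$, that $\|d(\nabla y_k)\|_{L^2}\le\delta_kt_k$, and that $|B^\pm\cap\{|u_k-u^\pm|>\delta_k\}|\to0$ whenever $u^\pm$ is finite. Let $F_k(s)$ be equal to $1$ for $s\le\delta_k$, to $0$ for $s\ge\sqrt{\delta_k}$, and to $2\log s/\log\delta_k-1$ in between. Define
\[
f_k:=\Phi_k(u_k),\qquad\Phi_k(\xi):=F_k(|\xi-u^+|)-F_k(|\xi-u^-|),
\]
omitting the first term if $u^+=\infty$. For large $k$ we have $|f_k|\le1$, $J_{f_k}\subset J_{y_k}$, and $\operatorname{Lip}\Phi_k\le C/\delta_k$. In measure, $f_k\to-1$ on $B^-$, while on $B^+$ the limit is $1$, or $0$ if $u^+=\infty$.

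\begin{lemma}[Separation]\label{lem:sep}
We have $\|\nabla f_k\|_{L^1(B)}\to0$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:rig} with $\delta=\delta_kt_k$ gives $u_k=v+p_j$ on $P_j$, where $\nabla p_j=(R_j-I)/t_k$ and $\|v\|_{L^\infty}+\|\nabla v\|_{L^2}\le C\delta_k$. For $\xi\in\R^N$ we have $|p_j-\xi|\le C(\delta_k+|u_k-\xi|)$ on $P_j$. Hence Lemma~\ref{lem:hardy} yields
\[
\int_B\frac{|\nabla u_k|}{\delta_k+|u_k-\xi|}\,dx\le\frac{\|\nabla v\|_{L^1}}{\delta_k}+C\sum_j\per(P_j)\le C .
\]
It remains to note that $|F_k'(s)|\le4/\big((\delta_k+s)|\log\delta_k|\big)$.
\end{proof}

Injectivity enters only through the next lemma.

\begin{lemma}[No overlap]\label{lem:overlap}
Let $u^+$ be finite, and let $E_k^+,E_k^-\subset B$ be disjoint sets with uniformly bounded perimeters. Suppose that $|u_k-u^\pm|\le\sqrt{\delta_k}$ on $E^\pm_k$ outside a set of measure $o(t_k)$. Then $|(E_k^++t_k\zeta)\cap E_k^-|=o(t_k)$.
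\end{lemma}
\begin{proof}
We drop the index $k$. Set $X:=(E^++tu^+)\cap(E^-+tu^-)$ and $\rho:=t\sqrt\delta$. We have to show that $|X|=o(t)$. Let $\psi$ be the mollification of $\chi_X$ at scale $\rho$. On $\overline B_\rho(\xi)$ we have $\psi\ge1-C\rho^{-N}|B_{2\rho}(\xi)\setminus X|$, and
\[
\int_X\rho^{-N}|B_{2\rho}(\xi)\setminus X|\,d\xi\le C\rho\per(X)=o(t).
\]
The sets $X^\pm:=X-tu^\pm\subset E^\pm$ are disjoint, and $|y(x)-(x+tu^\pm)|\le\rho$ on $X^\pm$ outside a set of measure $o(t)$. Therefore $\int_{X^\pm}\psi(y)\,dx\ge|X|-o(t)$. Note that $0\le\psi\le1$, and that $(1-\det F)_+\le Cd(F)$ whenever $\det F>0$. By injectivity and the area formula,
\[
|X|=\int_{\R^N}\psi\,d\xi\ge\int_{X^+\cup X^-}\psi(y)\det\nabla y\,dx\ge2|X|-o(t)-C\|d(\nabla y)\|_{L^1}=2|X|-o(t).\qedhere
\]
\end{proof}

\begin{lemma}[Cell estimate]\label{lem:cell}
Let $\tilde f_k\in SBV^2(B)$ be such that $\haus(J_{\tilde f_k})$ and $\|\nabla\tilde f_k\|_{L^1}$ are bounded and $\|\tilde f_k-f_k\|_{L^1}=o(t_k)$. Then
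\[
\omega_{N-1}\varphi(\zeta,\nu)\le\liminf_k\big(\haus(J_{\tilde f_k}\cap Z)+2\|\nabla\tilde f_k\|_{L^1}\big).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:coarea} there is $s_k\in(\frac14,\frac34)$ such that the boundaries of $E^\pm_k:=\{\pm\tilde f_k>s_k\}$ have area at most $2\|\nabla\tilde f_k\|_{L^1}$ in $B\setminus J_{\tilde f_k}$. So it suffices to show that $\Sigma_k:=Z\cap(\partial^*E_k^+\cup\partial^*E_k^-)$ satisfies $\liminf_k\haus(\Sigma_k)\ge\omega_{N-1}\varphi(\zeta,\nu)$. We pass to a subsequence attaining this lower limit.

Since $E_k^-\to B^-$, the lower semicontinuity of the perimeter settles the case $\varphi=1$. Assume now that the jump is closing. Then $E_k^\pm\to B^\pm$, and Lemma~\ref{lem:overlap} applies because $|E_k^\pm\setminus\{\pm f_k>0\}|\le4\|\tilde f_k-f_k\|_{L^1}$. Let $H_k:=B\setminus(E_k^+\cup E_k^-)$. The set $\Sigma_k$ is the disjoint union of $I_k:=Z\cap\partial^*E_k^+\cap\partial^*E_k^-$ and $Z\cap\partial^*H_k$.

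\step{1}{Direction $\tau$} By the lower semicontinuity of the variation of $\chi_{E_k^+}-\chi_{E_k^-}$ in the direction $\tau$,
\begin{equation}\label{eq:tau}
\liminf_k\Big(2\haus(I_k)+\int_{Z\cap\partial^*H_k}|\nu_{H_k}\cdot\tau|\,d\haus\Big)\ge2\omega_{N-1}\cos\alpha .
\end{equation}

\step{2}{Direction $n$} Put $h_k:=t_k|\zeta|$. For $x'\in\nu^\perp$ with $|x'|<1$, let $\chi^\pm_k(s):=\chi_{E_k^\pm}(x'+sn)$. By Fubini's theorem and Lemma~\ref{lem:overlap}, along a subsequence and for a.e.\ $x'$, we have $\chi_k^+\to\chi_{(0,1)}$ and $\chi_k^-\to\chi_{(-1,0)}$ in $L^1(-1,1)$, as well as
\begin{equation}\label{eq:line}
\int_{-1}^1\chi_k^+(s+h_k)\,\chi_k^-(s)\,ds=o(h_k).
\end{equation}
We claim that, for such $x'$ and all large $k$, the slice of $H_k$ has at least two boundary points in $(-1,1)$. Otherwise, for infinitely many $k$, this slice is empty or is an interval of vanishing length at one end. Take $\varrho\in C^1_c(-1,1)$ with $0\le\varrho\le1$ and $\varrho(0)=1$. Then $\chi_k^-=1-\chi_k^+$ on $\supp\varrho$ for infinitely many $k$. For these $k$, the integral in \eqref{eq:line} is at least
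\[
\int\varrho(s)\big(\chi_k^+(s+h_k)-\chi_k^+(s)\big)\,ds=\int\big(\varrho(s-h_k)-\varrho(s)\big)\chi_k^+(s)\,ds=h_k(1+o(1)),
\]
a contradiction. By slicing and Fatou's lemma, the claim gives
\begin{equation}\label{eq:n}
\liminf_k\int_{Z\cap\partial^*H_k}|\nu_{H_k}\cdot n|\,d\haus\ge2\omega_{N-1}\sin\alpha .
\end{equation}

\step{3}{Calibration} Let $0\le c\le\frac12$. Multiply \eqref{eq:tau} by $c$ and \eqref{eq:n} by $\sqrt{1-c^2}$, and add. The resulting weight is $2c\le1$ on $I_k$, and $c|\nu_{H_k}\cdot\tau|+\sqrt{1-c^2}|\nu_{H_k}\cdot n|\le1$ on $\partial^*H_k$. We conclude by \eqref{eq:dual}.
\end{proof}

In the reference configuration, a crack can have more area than either of its deformed faces. To estimate $\mathcal S$ we therefore remove the fine structure of $J_{f_k}$.

\begin{lemma}[Coarse graining]\label{lem:coarse}
In the situation of Proposition~\ref{prop:jump}(ii), for every $\theta>0$ there are $\tilde f_k$ as in Lemma~\ref{lem:cell} such that, for large $k$,
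\[
\|\nabla\tilde f_k\|_{L^1}\le\theta,\qquad\haus(J_{\tilde f_k}\cap Z)\le\tfrac12\sigma_{y_k}(Z')+\theta .
\]
\end{lemma}
\begin{proof}
Let $\ell_k:=t_k^{3/2}$ and $\mu_k(A):=\haus(J_{y_k}\cap A)+\sigma_{y_k}(A)+t_k^{-2}\int_AW(\nabla y_k)\,dx$. Then $\mu_k(B)\le M$ for some $M$.

\step{1}{A single cube} Fix $\Lambda>1$. We claim that there is a sequence $o_k\to0$ such that every cube $Q\subset B$ of side $\ell_k$ with $\mu_k(Q)\le\Lambda\ell_k^{N-1}$ carries a piecewise constant function $f_Q$ with $|f_Q|\le1$ and
\begin{equation}\label{eq:cube}
\|f_k-f_Q\|_{L^1(Q)}\le o_k\ell_k^N,\qquad2\haus(J_{f_Q})\le\sigma_{y_k}(Q)+o_k\ell_k^{N-1}.
\end{equation}
It suffices to prove this along a subsequence of any given sequence of such cubes. Translate and dilate both variables to obtain maps $z_k$ on the unit cube, still denoted by $Q$. Their jump areas and surface energies are bounded by $\Lambda$, and $\int_QW(\nabla z_k)\,dx\le\Lambda t_k^{1/2}$. The function $f_k$ becomes $\Phi_k\big(t_k^{1/2}(z_k-\id)\big)$, where $t_k^{1/2}\operatorname{Lip}\Phi_k\to0$.

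By Theorem~\ref{thm:rig}, $z_k=R^k_jx+b^k_j+v_k$ on $P^k_j$, with $\|v_k\|_{L^\infty}+\|\nabla v_k\|_{L^2}\to0$. Along a subsequence, $P^k_j\to P_j$, $R^k_j\to R_j$, and each difference $b^k_i-b^k_j$ converges or tends to infinity. Group the indices with $|P_j|>0$ into classes $c$ within which the differences converge. Let $b^k_c$ be the sequence $b^k_j$ for one index $j\in c$, and let $P^c:=\bigcup_{j\in c}P_j$. Along a further subsequence, $f_k$ converges in $L^1$ to a function $\bar f$ that is constant on each $P^c$.

Take finitely many classes and test functions with $|\eta_c|\le1$. For large $k$, the function $\eta^k(x,\xi):=\sum_c\eta_c(x,\xi-b^k_c)$ satisfies $|\eta^k|\le1$. By (W3), the minors $\cof\nabla z_k$ and $\det\nabla z_k$ are equi-integrable. With $a_j(x):=R_jx+\lim_k(b^k_j-b^k_c)$ for $j\in c$, Vitali's theorem and \eqref{eq:GG} give
\[
\mathcal S_{z_k}(\eta^k)\to\sum_c\sum_{j\in c}\int_{Q\cap\partial^*P_j}\eta_c(x,a_j(x))\cdot R_j\nu_{P_j}\,d\haus .
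\]
The inner sum is the action of a finite vector measure on $\eta_c$. Over a.e.\ point of $Q\cap\partial^*P^c$ exactly one index $j\in c$ contributes, so this measure has total variation at least $\haus(Q\cap\partial^*P^c)$. Consequently,
\[
2\haus(J_{\bar f})\le\sum\nolimits_c\haus(Q\cap\partial^*P^c)\le\liminf\nolimits_k\sigma_{z_k}(Q),
\]
which proves the claim.

\step{2}{Gluing} Fix $\rho\in(0,1)$ and consider a grid of cubes of side $\ell_k$. The margin of a cube $Q$ is $\overline Q\setminus Q'$, where $Q'$ is the concentric cube of side $(1-\rho)\ell_k$. By averaging over translations, we choose the grid so that the margins have total $\mu_k$-measure at most $N\rho M$. For each grid cube $Q\subset B$ we define $f_Q$ according to the density $m_Q:=\mu_k(Q)/\ell_k^{N-1}$.

If $m_Q>\Lambda$, set $f_Q:=0$. There are at most $M\Lambda^{-1}\ell_k^{1-N}$ such cubes. If $\Lambda^{-1}\le m_Q\le\Lambda$, take $f_Q$ from Step 1. There are at most $M\Lambda\ell_k^{1-N}$ such cubes. If $m_Q<\Lambda^{-1}$, let $f_Q$ be a median of $f_k$ in $Q$. The relative isoperimetric inequality and \eqref{eq:coarea} then give
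\[
\|f_k-f_Q\|_{L^1(Q)}\le C\ell_k\|\nabla f_k\|_{L^1(Q)}+C\haus(J_{f_k}\cap Q)^{\frac N{N-1}}\le C\ell_k\big(\|\nabla f_k\|_{L^1(Q)}+\Lambda^{-\frac1{N-1}}\mu_k(Q)\big).
\]
Summing over the three types of cubes and using Lemma~\ref{lem:sep}, we find
\begin{equation}\label{eq:sum}
\sum\nolimits_Q\|f_k-f_Q\|_{L^1(Q)}\le\ell_k\big(CM\Lambda^{-\frac1{N-1}}+o(1)\big).
\end{equation}
Take $\psi_Q\in C_c^\infty(Q;[0,1])$ with $\psi_Q=1$ on $Q'$ and $|\nabla\psi_Q|\le C/(\rho\ell_k)$, and set
\[
\tilde f_k:=f_k+\sum\nolimits_Q\psi_Q(f_Q-f_k).
\]
By \eqref{eq:sum}, $\|\tilde f_k-f_k\|_{L^1}=o(t_k)$ and $\|\nabla\tilde f_k\|_{L^1}\le C\rho^{-1}M\Lambda^{-1/(N-1)}+o(1)$. In each $Q'$, the only jumps are those of $f_Q$. By \eqref{eq:cube}, the total jump area is bounded, and $\haus(J_{\tilde f_k}\cap Z)\le\frac12\sigma_{y_k}(Z')+N\rho M+o(1)$. Choose first $\rho$ small and then $\Lambda$ large.
\end{proof}

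\begin{proof}[Proof of Proposition~\ref{prop:jump}]
Claim (i) is Lemma~\ref{lem:cell} for $\tilde f_k=f_k$, combined with Lemma~\ref{lem:sep}. Claim (ii) follows from Lemmas~\ref{lem:cell} and~\ref{lem:coarse} by letting $\theta\to0$.
\end{proof}

\section{$\Gamma$-convergence of the energies}\label{sec:gamma}

\subsection{Compactness and lower bound}
We use the blow-up method of Fonseca and M\"uller \cite{FM}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)--(ii)]
Claim (i) follows from (W2) and Proposition~\ref{prop:comp}. For (ii), we may assume that the energies have a finite limit and that the measures
\[
\mu^1_k:=\haus\llcorner J_{y_k},\qquad\mu^2_k:=\lambda\sigma_{y_k},\qquad\mu^3_k:=\eps_k^{-2}W(\nabla y_k)\,dx
\]
converge weakly$^*$ to $\mu^1,\mu^2,\mu^3$. The set $S:=(\Om\cap\partial^*D_u)\cup(J_u\cap D_u^{(0)})$ is rectifiable. Let $\vartheta_i$ be the density of $\mu^i$ with respect to $\haus\llcorner S$.

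At a.e.\ $x_0\in S$, as $r\to0$, the measures $r^{1-N}\mu^i(x_0+r\,\cdot)$ converge to $\vartheta_i(x_0)\haus\llcorner\nu^\perp$. At the same time, $u(x_0+r\,\cdot)$ converges in measure to distinct values $u^\pm$ on the two sides of $\nu^\perp$, where $u^+=\infty$ precisely if $x_0\in\partial^*D_u$. By a diagonal argument, choose $r_k\to0$ with $t_k:=\eps_k/r_k\to0$ such that $r_k^{1-N}\mu^i_k(x_0+r_k\,\cdot)$ and $u_k(x_0+r_k\,\cdot)$ have these same limits in $B_4(0)$. Set
\[
\hat y_k(x):=\frac{y_k(x_0+r_kx)-x_0}{r_k}=x+t_ku_k(x_0+r_kx).
\]
Then $\int_BW(\nabla\hat y_k)\,dx=r_kt_k^2\cdot r_k^{1-N}\mu^3_k(B_{3r_k}(x_0))=o(t_k^2)$, so $(\hat y_k)_k$ is a blow-up sequence. Proposition~\ref{prop:jump}, with $Z'$ shrinking to $\overline Z$, gives $\vartheta_1(x_0)\ge\varphi(\zeta,\nu)$ and $\vartheta_2(x_0)\ge2\lambda\varphi(\zeta,\nu)$. Integrating over $S$ and adding \eqref{eq:bulk}, we obtain (ii).
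\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
We encode $u\in\mathcal A$ by $z=(w,\psi)$, where $w:=(u-g)\chi_{\Om\setminus D}$, $\psi:=\chi_D$, and $D:=D_u$. Thus $z=0$ on $U$. The $\Gamma$-upper limit is lower semicontinuous. So we may replace $u$ by states that are arbitrarily close to it in measure, at the cost of an arbitrarily small error in the energy. In Steps 1 and 2 we make such replacements without changing the notation.

\step{1}{Regularity and support} Apply Corollary~\ref{cor:struct} to $w$ and let $E_m:=P_1\cup\dots\cup P_m$. By the local structure of Caccioppoli partitions, $\haus(\Om\cap\partial^*E_m)\to0$ and $\haus(J_w\setminus E_m^{(1)})\to0$. As $\varphi\le2$, we may replace $w$ by $w\chi_{E_m}$. Hence we assume $z\in SBV^2\cap L^\infty$.

Cover the compact null set $\overline\Gamma\cap\partial\Om$ by a finite union $V$ of open balls with small total perimeter, and set $z=0$ in $V$. Since $\Om$ is Lipschitz, $\overline\Omega\cap\overline U\subset\overline\Gamma$. So $\supp z$ now meets $\overline U$ only in the compact set $\overline\Gamma\setminus V\subset\Om$. Multiply a smooth inward transversal field for $\Omega$ by a nonnegative cut-off function that is compactly supported in $\Om$ and equal to one on $\overline\Gamma\setminus V$. Transport $z$ by the flow of this field for a short time. The energy changes little, because the flow is $C^1$-close to the identity and $\varphi$ is bounded and continuous for $\zeta\ne0$. Hence we assume $\supp z\cap\overline U=\emptyset$.

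\step{2}{Staircases} Let $\varphi_0(\zeta,\nu):=1$ if $\zeta\cdot\nu>0$, and $\varphi_0(\zeta,\nu):=2$ otherwise. This function is upper semicontinuous, and it differs from $\varphi$ only for $0\le\alpha<\pi/3$. Fix such a pair $(\zeta,\nu)$ and $\theta>0$. We claim that there is a diffeomorphism $\Psi$ of $B_1$, equal to the identity near $\partial B_1$, such that $M:=\Psi(\nu^\perp\cap B_1)$ satisfies
\begin{equation}\label{eq:stair}
\int_M\varphi_0(\zeta,\nu_M)\,d\haus<\omega_{N-1}\big(\varphi(\zeta,\nu)+\theta\big).
\end{equation}
Let $n=-\zeta/|\zeta|$ and $\nu=\cos\alpha\,\tau+\sin\alpha\,n$ as before. Let $\nu_1,\nu_2$ be the unit vectors given by the same formula with the angles $-\delta$ and $\pi/3$, for a small $\delta>0$. Then $\varphi_0(\zeta,\nu_1)=1$, $\varphi_0(\zeta,\nu_2)=2$, and $\nu=A_1\nu_1+A_2\nu_2$ with $A_1,A_2>0$. A periodic sawtooth graph over $\nu^\perp$ with the normals $\nu_1,\nu_2$ costs $A_1+2A_2$ per unit area, and
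\[
A_1+2A_2\to\frac{\sin(\pi/3-\alpha)+2\sin\alpha}{\sin(\pi/3)}=\cos\alpha+\sqrt3\sin\alpha\qquad\text{as }\delta\to0 .
\]
Let $\gamma$ be its profile with slightly rounded corners, extended constantly in the direction $\nu$. Set $\Psi(x):=x+s\,\beta(x)\gamma(x/s)\nu$, where $\beta\in C_c^\infty(B_1;[0,1])$ equals one on most of $B_1$. For small $s$ this is a diffeomorphism, and the slopes of $M$ are bounded independently of $\beta$. This proves \eqref{eq:stair}.

Now consider the points $x_0\in J_w\cap D^{(0)}$ at which $0\le\alpha<\pi/3$. At almost all of them, $J_z$ has a tangent plane, the traces and the normal are approximately continuous along $J_z$, and $\int_{B_r(x_0)}|\nabla z|^2\,dx=o(r^{N-1})$. Choose $\Psi$ for the jump and the normal at $x_0$, rescale it to $B_r(x_0)$, and replace $z$ by $z\circ\Psi^{-1}$ in this ball. By upper semicontinuity and \eqref{eq:stair}, for small $r$ the new surface energy in the ball, computed with $\varphi_0$, exceeds the old one, computed with $\varphi$, by at most $2\theta\haus(J_z\cap B_r(x_0))$. The bulk energy changes by $o(r^{N-1})$.

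By the Vitali--Besicovitch theorem, finitely many disjoint small balls of this kind, compactly contained in $\Omega$, cover the set under consideration up to area $\theta$. Therefore it suffices to bound the $\Gamma$-upper limit by
\begin{equation}\label{eq:E0}
\frac12\int_{\Om\setminus D}\mathcal Q(e(g+w))\,dx+(1+2\lambda)\int_{J_z}h(z^+,z^-,\nu_z)\,d\haus .
\end{equation}
Here $h:=1$ if $\max\{\psi^+,\psi^-\}>\frac34$ or $(w^+-w^-)\cdot\nu>0$, and $h:=2$ otherwise. This function is upper semicontinuous.

\step{3}{Polyhedral cracks} Extend $z$ by reflection to a larger ball $O$, so that $\haus(J_z\cap\partial\Om)=0$ and $z=0$ near $\overline{U'}$ for some open set $U'$ with $\overline U\subset U'\subset\subset O$. Let $z_i$ and $\Sigma_i$ be given by Theorem~\ref{thm:CT}, so that $\haus(\Sigma_i\cap\overline{U'})\to0$. Multiply $z_i$ by a fixed smooth cut-off function $\chi$ with $\chi=0$ near $\overline U$ and $\chi=1$ outside $U'$, and call the result $z_i=(w_i,\psi_i)$ again. The compact set $\Sigma:=\Sigma_i\cap\overline{\Om}\cap\supp\chi$ satisfies
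\[
\int_\Sigma h(z_i^+,z_i^-,\nu)\,d\haus\le\int_{J_z}h(z^+,z^-,\nu_z)\,d\haus+o(1)\qquad\text{as }i\to\infty .
\]

Outside a closed null set, $\Sigma_i$ is locally a hyperplane, with $z_i$ Lipschitz on each side. Call such a point of $\Sigma$ \emph{good} if $h=1$ there. The good points form a relatively open set. So the remaining part $\Sigma^b\subset\Sigma$ is a compact subset of finitely many hyperplanes, and its open $\rho$-neighborhood $H$ has volume at most $2\rho(\haus(\Sigma^b)+o(1))$ as $\rho\to0$. Thus we can choose $\rho$ so small that $H\cap U=\emptyset$, $|H|\le1/i$, and $\per(H)\le2\haus(\Sigma^b)+1/i$.

Since $\nabla\psi_i\to0$ in $L^1$, formula \eqref{eq:coarea} gives levels $s_i\in(\frac12,\frac34)$ with $\haus(\Om\cap\partial^*\{\psi_i>s_i\}\setminus\Sigma)\to0$. Put
\[
D_i:=\Om\cap\big(\{\psi_i>s_i\}\cup H\big),\qquad K_i:=\Om\cap\big(\partial^*D_i\cup(\Sigma\setminus H)\big).
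\]
Then $D_i\to D$ in measure, $D_i\cap U=\emptyset$, and
\begin{equation}\label{eq:K}
\haus(K_i)\le\haus(\Sigma\setminus\Sigma^b)+2\haus(\Sigma^b)+o(1)\le\int_{J_z}h(z^+,z^-,\nu_z)\,d\haus+o(1).
\end{equation}

\step{4}{Injective deformations} Fix $i$ and a vector $\xi_0$ with $|\xi_0|=\operatorname{diam}\Om+1$. Define
\[
y_\eps:=\id+\eps(g+w_i)\ \text{ in }\Om\setminus D_i,\qquad y_\eps:=\id+\xi_0\ \text{ in }D_i .
\]
For small $\eps$, the Jacobian is positive and the images of the two sets are disjoint. We claim that $y_\eps$ is injective on $\Om\setminus(D_i\cup\Sigma_i)$ for small $\eps$.

Otherwise there are points $x_\eps\ne x_\eps'$ in this set with equal images, along a sequence $\eps\to0$. Then $|x_\eps-x_\eps'|\le C\eps$, and we may assume that both points converge to some $x_0\notin H$. They cannot lie in a set on which $g+w_i$ is Lipschitz. So $x_0$ is a good point of $\Sigma$, and they lie on opposite sides of it, say $(x_\eps-x'_\eps)\cdot\nu>0$. If one trace of $\psi_i$ at $x_0$ exceeded $\frac34$, one of the two points would lie in $D_i$. Hence $[w_i](x_0)\cdot\nu>0$, and
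\[
\big(y_\eps(x_\eps)-y_\eps(x'_\eps)\big)\cdot\nu>\eps\big([w_i](x_0)\cdot\nu+o(1)\big)>0,
\]
a contradiction. Thus $y_\eps\in\mathcal Y_\eps$.

We have $J_{y_\eps}\subset K_i$. Every point of $\Om$ has a neighborhood that splits into at most three sets, with interfaces in $K_i$, on each of which $y_\eps$ agrees with a $(1+C\eps)$-Lipschitz map. By \eqref{eq:GG2} and a partition of unity, $\mathcal S(y_\eps)\le2(1+C\eps)^{N-1}\haus(K_i)$. Since $\nabla(g+w_i)$ is bounded, Taylor's formula gives
\[
\limsup_{\eps\to0}\mathcal E_\eps(y_\eps)\le\frac12\int_{\Om\setminus D_i}\mathcal Q(e(g+w_i))\,dx+(1+2\lambda)\haus(K_i).
\]
The displacements $(y_\eps-\id)/\eps$ converge to $g+w_i$ outside $D_i$ and to $\infty$ in $D_i$. Letting $i\to\infty$ and using \eqref{eq:K}, we obtain the bound \eqref{eq:E0}. A diagonal argument and claim (ii) complete the proof.
\end{proof}

\section{Applications}\label{sec:appl}

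\subsection{Minimizers and the contact condition}
The first corollary is the standard consequence of compactness and $\Gamma$-convergence.

\begin{corollary}[Convergence of minimizers]
The functional $\mathcal E$ attains its minimum on $\mathcal A$, and $\inf_{\mathcal Y_\eps}\mathcal E_\eps\to\min_{\mathcal A}\mathcal E$. If $\mathcal E_\eps(y_\eps)-\inf_{\mathcal Y_\eps}\mathcal E_\eps\to0$, then the displacements $(y_\eps-\id)/\eps$ converge in measure, up to subsequences, to a minimizer of $\mathcal E$.
\end{corollary}

Since $\varphi(\zeta,\nu)>1$ exactly when $\zeta\cdot\nu<0$, we also obtain the counterpart of the two results of \cite{ADF} in every dimension and without second gradients.

\begin{corollary}[Contact condition]
Let $u\in\mathcal A$ be finite a.e. Then $[u]\cdot\nu_u\ge0$ holds $\haus$-a.e.\ on $J_u$ if and only if there are $y_\eps\in\mathcal Y_\eps$ such that $(y_\eps-\id)/\eps\to u$ in measure and
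\[
\mathcal E_\eps(y_\eps)\to\frac12\int_{\Om}\mathcal Q(e(u))\,dx+(1+2\lambda)\haus(J_u).
\]
\end{corollary}

\subsection{Tension and compression}
The linear Griffith energy is even in $u$, so it cannot distinguish tension from compression. The limit \eqref{eq:E} does.

\begin{example}[Failure of a bar]
Let $A\subset\R^{N-1}$ be a bounded Lipschitz domain, $\Omega=A\times(0,1)$, $\Om=A\times(-1,2)$, and $g=s\min\{1,(x_N)_+\}e_N$. The minimum $m(s)$ of $\mathcal E$ satisfies
\[
\lim_{s\to+\infty}m(s)=(1+2\lambda)\haus(A),\qquad\lim_{s\to-\infty}m(s)=2(1+2\lambda)\haus(A).
\]
A horizontal crack gives the upper bounds. For the lower bounds, divide the minimizers by $|s|$. This keeps the surface energy and makes the bulk energy tend to zero. By Theorem~\ref{thm:main}, $\mathcal E$ is coercive and lower semicontinuous, also with $W$ replaced by any positive multiple. We thus obtain a state $u$ for the datum $s=\pm1$ whose surface energy is at most the lower limit of $m$, and which satisfies $e(u)=0$ outside $D_u$.

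By Corollary~\ref{cor:struct} and Theorem~\ref{thm:CGP}, $u$ is piecewise rigid outside $D_u$. Almost every vertical line through $A$ meets $\partial^*D_u\cup J_u$, which settles the case of tension. In compression, a line that meets this set only once does so at a point where $[u]=-e_N$ and $\nu_u\cdot e_N>0$. There $\varphi\ge2\nu_u\cdot e_N$ by \eqref{eq:dual}. So each line contributes at least $2$ in the slicing formula.
\end{example}

\section*{Appendix: piecewise rigidity}
\setcounter{theorem}{0}\setcounter{equation}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Theorem~\ref{thm:rig}. As in \cite{F18}, we cut the body into pieces with uniform constants. The pieces are required to have a regular boundary measure and to satisfy an isoperimetric inequality, two conditions familiar from \cite{DS}. On such pieces we argue by approximation and a level set estimate, in the manner of Caffarelli and Peral \cite{CP}. Let $\beta:=(N-1)/N$.

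\begin{definition}[Regular pieces]
A bounded set $P$ of finite perimeter with $|P|>0$ is $\Lambda$-regular with respect to a Borel set $K$ if
\begin{align}
\haus\big(B_r(x)\cap(\partial^*P\cup(K\cap P^{(1)}))\big)&\le\Lambda r^{N-1}&&\text{for all balls},\label{eq:U}\\
\min\{|A|,|P\setminus A|\}^\beta&\le\Lambda\,\haus(\partial^*A\cap P^{(1)}\setminus K)&&\text{for all }A\subset P\text{ of finite perimeter}.\label{eq:I}
\end{align}
\end{definition}

\begin{lemma}[Decomposition]\label{lem:dec}
Let $K\subset O$ be rectifiable with $\haus(K)<\infty$. There is a Caccioppoli partition of $O$ into $\Lambda$-regular pieces whose total perimeter is at most $C\haus(K\cup\partial O)$. Both $\Lambda$ and $C$ depend only on $N$.
\end{lemma}
\begin{proof}
Let $S:=K\cup\partial O$ and $\mu:=\haus\llcorner S$. Choose a dyadic grid whose hyperplanes are $\mu$-null and which has a cube $Q_0\supset\overline O$. We consider only dyadic subcubes of $Q_0$, and write $\ell(Q)$ for their sides.

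\step{1}{Removing dense cubes} Call $Q$ dense if $\mu(Q)\ge\Lambda_0\ell(Q)^{N-1}$. By the upper density bound for $\haus$, we can fix $\Lambda_0=\Lambda_0(N)\ge2$ such that $\mu$-a.e.\ point lies in only finitely many dense cubes.

For $m\in\mathbb N$ we define weights $r_m$ and a family $\mathcal F_m$, proceeding from small to large cubes. In generation $m$, let $r_m(Q):=\mu(Q)$. A cube belongs to $\mathcal F_m$ if $r_m(Q)\ge\Lambda_0\ell(Q)^{N-1}$. A cube of an earlier generation receives the weight $\ell(Q')^{N-1}$ from each child $Q'\in\mathcal F_m$, and the weight $r_m(Q')$ from each other child. Then $r_m\le\mu$, so the cubes of $\mathcal F_m$ are dense. Before generation $m$ we have $r_m(Q)\le2\Lambda_0\ell(Q)^{N-1}$. Each selected cube lowers the total weight by at least $\ell(Q)^{N-1}$, whence $\sum_{\mathcal F_m}\ell(Q)^{N-1}\le\mu(Q_0)$.

Along a subsequence, the membership of each cube in $\mathcal F_m$ stabilizes. Let $\mathcal F$ be the limit family, and let $\mathcal M(T)$ consist of the maximal cubes of $\mathcal F$ strictly contained in $T$. By Fatou's lemma and the choice of $\Lambda_0$, we have $\sum_{\mathcal F}\ell(Q)^{N-1}\le\mu(Q_0)$ and
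\begin{equation}\label{eq:pack}
\mu\Big(T\setminus\bigcup\mathcal M(T)\Big)+\sum_{Q\in\mathcal M(T)}\ell(Q)^{N-1}\le2\Lambda_0\ell(T)^{N-1}\qquad\text{for every dyadic cube }T .
\end{equation}
For $Q\in\mathcal F\cup\{Q_0\}$, the sets $D_Q:=O\cap Q\setminus\bigcup\mathcal M(Q)$ partition $O$ up to a null set. Let $S_Q$ be the union of $S\cap Q\setminus\bigcup\mathcal M(Q)$, of the boundaries of the cubes in $\mathcal M(Q)$, and of $\partial Q$ if $Q\neq Q_0$. Then $S_Q$ contains $\partial^*D_Q$ and $K\cap D_Q^{(1)}$, and $\sum_Q\haus(S_Q)\le C\haus(S)$. Covering a ball by boundedly many dyadic cubes of comparable size and using \eqref{eq:pack}, we also get $\haus(S_Q\cap B_r(x))\le Cr^{N-1}$.

\step{2}{A minimal partition} Fix $D=D_Q$ and $S'=S_Q$. For a Caccioppoli partition $\mathcal P=(P_j)_j$ of $D$, let $\Xi:=\bigcup_j\partial^*P_j\setminus S'$ be its set of cuts. With a small constant $\theta=\theta(N)$, consider
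\[
\mathcal J(\mathcal P):=\haus(\Xi)-\theta\sum\nolimits_j|P_j|^\beta=\sum\nolimits_j\Big(\tfrac12\haus(\partial^*P_j\setminus S')-\theta|P_j|^\beta\Big).
\]
We have $\sum_j\per(P_j)\le2\haus(\Xi)+2\haus(S')$. By the isoperimetric inequality, $\mathcal J(\mathcal P)\le0$ implies $\haus(\Xi)\le\haus(S')$. The trivial partition has $\mathcal J\le0$. So a minimizing sequence, ordered by volume, converges up to subsequences. Each summand of $\mathcal J$ is lower semicontinuous, as one sees by approximating $S'$ from inside by compact sets. It remains to control the small pieces.

Given $\eta>0$, take finitely many disjoint compact subsets of $S'$, each contained in a $1$-Lipschitz graph, whose union $S''$ satisfies $\haus(S'\setminus S'')\le\eta$. Apply the trace inequality on both sides of each graph, with cut-off functions of disjoint supports. This gives $\per(A)\le C\haus(\partial^*A\setminus S'')+C_\eta|A|$ with $C=C(N)$. If $|A|$ is small in terms of $\eta$, the last term can be absorbed, and $\theta|A|^\beta\le\frac12\haus(\partial^*A\setminus S'')$. Hence the pieces of index at least $m$ contribute at least $-\eta$ to $\mathcal J$ for all large $m$, uniformly along the sequence. Therefore the limit partition is a minimizer.

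Splitting a piece $P$ of the minimizer into $A$ and $P\setminus A$ increases $\sum_j|P_j|^\beta$ by at least $(2-2^\beta)\min\{|A|,|P\setminus A|\}^\beta$. So minimality gives \eqref{eq:I}. Comparing with the partition into $D\cap B_r$ and the sets $P_j\setminus B_r$, we find for a.e.\ $r$ that
\[
\haus(\Xi\cap B_r)\le Cr^{N-1}+\theta\sum\nolimits_j|P_j\cap B_r|^\beta\le Cr^{N-1}+C\theta\,\haus\big((\Xi\cup S')\cap B_r\big).
\]
For small $\theta$ this yields \eqref{eq:U}. Collect the partitions of all the sets $D_Q$.
\end{proof}

\begin{lemma}[Almost rigid sequences]\label{lem:seq}
Let $B$ be a ball, $1<q\le2$, $t_k>0$, and $y_k\in GSBV^2(B;\R^N)$ with bounded jump area. Suppose that $G_k:=(\nabla y_k-I)/t_k$ satisfies $\|G_k\|_{L^q}\le1$ and that $\|d(\nabla y_k)\|_{L^q}/t_k\to0$. Then, along a subsequence, $G_k\to G$ in $L^1$. Moreover, for every Borel set $\mathcal Z$ of matrices there are sets $A_k\to\{G\in\mathcal Z\}$ with $\haus(B\cap\partial^*A_k\setminus J_{y_k})\to0$.
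\end{lemma}
\begin{proof}
If $t_k\to\infty$, then $G_k\to0$ and the claim is trivial. So let $t_k\to t\in[0,\infty)$.

\step{1}{Strong convergence} Let $Q$ be a unit cube, $L\ge2$, and $y=\id+w$ with $\haus(J_y\cap Q)\le L^{1-2q}$. Put $s:=\|\nabla w\|_{L^q(Q)}$ and $r:=(1+q)/2$. We claim that, for some rotation $R$,
\begin{equation}\label{eq:loc}
\|\nabla y-R\|_{L^1(Q)}\le C\|d(\nabla y)\|_{L^q(Q)}+CL^{1-q/r}s .
\end{equation}
We may assume $s>0$. Truncate each component of $w$ at distance $L^qs$ from a median. By \eqref{eq:coarea} and the relative isoperimetric inequality, this changes $w$ on a set of measure at most $CL^{-q}$. The truncation $\bar w$ satisfies $|D^s\bar w|(Q)\le CL^{1-q}s$. Hence the maximal function of $|D\bar w|$ exceeds $Ls$ on a set of measure at most $CL^{-q}$. Off this set, $\bar w$ is $CLs$-Lipschitz. So there is a $CLs$-Lipschitz map $v$ with $|\{v\ne w\}|\le CL^{-q}$. Now \eqref{eq:FJM} for $\id+v$, with the exponent $r$, gives \eqref{eq:loc}.

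Tile $B$, up to a boundary layer, by cubes of side $\ell$. Those that violate the rescaled bound on the jump area have total volume at most $C_L\ell$. On the others, apply \eqref{eq:loc} after rescaling. We find that $G_k$ is within $L^1$-distance
\[
CL^{1-q/r}+(C_L\ell)^{1-1/q}+o(1)
\]
of a map that is constant on the cubes and zero in the boundary layer. Thus $(G_k)_k$ is precompact in $L^1$. Its limit satisfies $I+tG\in SO(N)$ a.e.\ if $t>0$, and $G$ is skew-symmetric a.e.\ if $t=0$.

\step{2}{Separation} It suffices to find the sets $A_k$ up to errors of order $\eta$, for any given $\eta>0$ and along a subsequence of any given subsequence. Apply Lemma~\ref{lem:cut} to $(y_k-\id)/t_k$ with $T=1/\eta$. We get uniformly bounded maps $\tilde u_k$ with $\nabla\tilde u_k=G_k$ and $\haus(J_{\tilde u_k}\setminus J_{y_k})\le C\eta$. Along a subsequence, $\tilde u_k\to\tilde u$ a.e., where $\tilde u\in SBV$ has finite jump area and $\nabla\tilde u=G$. By Theorem~\ref{thm:CGP}, applied to $\id+t\tilde u$ or to $\tilde u$, we have $\tilde u=\sum_ip_i\chi_{E_i}$ for a Caccioppoli partition and distinct affine maps $p_i$. For fixed $i$ and $s>0$,
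\[
\limsup_k\frac1s\int_{\{|\tilde u_k-p_i|<s\}}|G_k-\nabla p_i|\,dx\le\sum_{j\ne i}\int_{E_j\cap\{|p_j-p_i|\le s\}}\frac{|\nabla p_j-\nabla p_i|}{|p_j-p_i|}\,dx .
\]
The right-hand side tends to zero as $s\to0$, by Lemma~\ref{lem:hardy} and dominated convergence. By \eqref{eq:coarea}, for small $s$ and suitable $s_k\in(s/2,s)$, the sets $\{|\tilde u_k-p_i|<s_k\}$ are close to $E_i$ and have small boundary outside $J_{\tilde u_k}$. Take the union over sufficiently many, but finitely many, indices $i$ with $\nabla p_i\in\mathcal Z$.
\end{proof}

\begin{proposition}[Rigidity of regular pieces]\label{prop:reg}
Let $P\subset O$ be $\Lambda$-regular with respect to $K$, and let $y\in GSBV^2(O;\R^N)$ with $J_y\cap P^{(1)}\subset K$. Then
\[
\min_{R\in SO(N)}\|\nabla y-R\|_{L^2(P)}\le C(N,\Lambda)\,\|d(\nabla y)\|_{L^2(P)} .
\]
\end{proposition}
\begin{proof}
Let $q:=3/2$. For $R\in SO(N)$, put $h:=|\nabla y-R|\chi_P$ and $f:=d(\nabla y)\chi_P$.

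\step{1}{A local estimate} We claim that there is $C_0=C_0(N,\Lambda)\ge1$ with the following property. For every $\vartheta>0$ there is $\varsigma=\varsigma(N,\Lambda,\vartheta)>0$ such that, for concentric balls with $r^N\le|P|$ and for $\kappa>0$,
\begin{equation}\label{eq:good}
\fint_{B_{2r}}h^q\le\kappa^q\quad\text{and}\quad\fint_{B_{2r}}f^q\le(\varsigma\kappa)^q\qquad\Longrightarrow\qquad|\{h>C_0\kappa\}\cap B_r|\le\vartheta|B_r| .
\end{equation}
Fix $C_1\ge1$ with $C_1^{-q}<\min\{\frac12,(2N\Lambda)^{-N}\}$, and let $C_0:=2C_1|B_2|^{1/q}$. Suppose that \eqref{eq:good} fails for $y_k,P_k,K_k,\kappa_k$ with $\varsigma_k\to0$. Normalize $r=1$ and $R=I$, and redefine $y_k:=\id$ outside $P_k$. By \eqref{eq:U}, Lemma~\ref{lem:seq} applies in $B_2$ with $t_k=|B_2|^{1/q}\kappa_k$. Let $A_k$ correspond to $A:=\{|G|>C_1\}$. Then $|A|\le C_1^{-q}$, and $|A\setminus P_k|\to0$ because $G_k=0$ outside $P_k$.

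For large $k$, the function $V_k(s):=|A_k\cap P_k\cap B_s|$ is at most $\frac12\le\frac12|P_k|$. So \eqref{eq:I} gives $V_k^\beta\le\Lambda(V_k'+o(1))$ a.e.\ in $(1,2)$. If $|A\cap B_1|>0$, it follows that $(V_k^{1/N})'\ge1/(2N\Lambda)$ for large $k$. Then $|A|\ge(2N\Lambda)^{-N}$, which is false. Hence $|G|\le C_1$ a.e.\ in $B_1$, and $|\{|G_k|>2C_1\}\cap B_1|\to0$. This is a contradiction.

\step{2}{A reverse H\"older inequality} Let $H^q$ and $F^q$ be the uncentered maximal functions of $h^q$ and $f^q$. Let $\kappa>\kappa_0$, where $\kappa_0^q:=5^N\omega_N^{-1}\fint_Ph^q$. For a.e.\ $x$ with $h(x)>C_0\kappa$ there is a largest radius $r$ with $\fint_{B_r(x)}h^q=\kappa^q$. It satisfies $(5r)^N\le|P|$ and $B_r(x)\subset\{H\ge\kappa\}$. If $F(x)\le\varsigma\kappa$, then \eqref{eq:good} applies to $B_{5r}(x)$. By Vitali's covering lemma,
\[
|\{h>C_0\kappa\}|\le5^N\vartheta\,|\{H\ge\kappa\}|+|\{F>\varsigma\kappa\}| .
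\]
Integrating against $2\kappa\,d\kappa$ and using the maximal theorem in $L^{2/q}$, we get
\[
C_0^{-2}\int h^2\le\kappa_0^2|P|+C\vartheta\int h^2+C\varsigma^{-2}\int f^2 .
\]
Since $C_0$ does not depend on $\vartheta$, the second term can be absorbed. Thus, for every $R\in SO(N)$,
\begin{equation}\label{eq:RH}
\fint_Ph^2\le C\Big(\fint_Ph^q\Big)^{2/q}+C\fint_Pf^2 .
\end{equation}

\step{3}{Conclusion} Normalize $|P|=1$. For $x\in P^{(1)}$ and $V(s):=|P\cap B_s(x)|$, condition \eqref{eq:I} gives $\min\{V,1-V\}^\beta\le\Lambda V'$. Hence $P\subset B_{2N\Lambda}(x)$ up to a null set.

Suppose that the proposition fails. Then there are $y_k$ and $P_k\subset B_{2N\Lambda}(0)$ with $|P_k|=1$ such that
\[
t_k:=\min_R\|\nabla y_k-R\|_{L^2(P_k)}=\|\nabla y_k-I\|_{L^2(P_k)}>0,\qquad\|d(\nabla y_k)\|_{L^2(P_k)}=o(t_k).
\]
Set $y_k:=\id$ outside $P_k$, and apply Lemma~\ref{lem:seq} with the exponent $2$ in a larger ball. Along a subsequence, $G_k\to G$ in $L^q$ and, by \eqref{eq:U}, $P_k\to P$. Applying \eqref{eq:I} to $A_k\cap P_k$, we see that every set $\{G\in\mathcal Z\}$ has zero or full measure in $P$. So $G$ equals a constant $G_0$ on $P$.

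Let $t$ be the limit of $t_k$. Put $R_k:=\exp(t_kG_0)$ if $t=0$, $R_k:=I+tG_0$ if $0<t<\infty$, and $R_k:=I$ if $t=\infty$. These are rotations, and $\|\nabla y_k-R_k\|_{L^q(P_k)}=o(t_k)$. Now \eqref{eq:RH} yields $t_k\le\|\nabla y_k-R_k\|_{L^2(P_k)}=o(t_k)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Apply Lemma~\ref{lem:dec} with $K=J_y$, and then Proposition~\ref{prop:reg} on each piece. The map $v_0:=y-\sum_jR_jx\,\chi_{P_j}$ satisfies $\|\nabla v_0\|_{L^2}\le C\delta$. Refine the partition by applying Lemma~\ref{lem:cut} to $v_0$ with $T=\delta$. This adds interfaces of area at most $C$ and provides the vectors $b_j$.
\end{proof}

\end{document}
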